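\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{a4wide}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\DeclareMathOperator{\cch}{cch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\fpt}{fpt}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Tensions with prescribed values and the circular choosability of maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

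\begin{document}
\maketitle

\begin{abstract}
We give a density condition under which a graph or signed graph has a circle-valued colouring whose vertex colours and edge differences lie in arbitrarily prescribed closed sets. It implies that the circular choosability of every graph is at most twice its fractional arboricity. Hence the supremum of the circular choosability of planar graphs is exactly $6$, which solves a problem of Mohar, and for planar graphs of girth at least $k$ it is exactly $2k/(k-2)$. Other consequences include a Heawood bound for circular choosability on every surface, orientable or non-orientable, and a lower bound on the density of critical graphs for every circular chromatic number.
\end{abstract}

\section{Introduction}

A colouring of the vertices of a graph by elements of an abelian group determines a tension, the difference of the colours along each edge. The colouring is proper when this tension is nowhere zero, and Tutte~\cite{tutte54} showed that one polynomial counts both nowhere-zero tensions and nowhere-zero flows. Goodall, Litjens, Regts and Vena~\cite{GLRV} carried this over to all maps, orientable or not. Their surface Tutte polynomial counts the local tensions and local flows that avoid the identity of a finite group. Such counting formulas are alternating sums and do not by themselves say when the objects counted exist.

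The existence question is most delicate when a whole range of values is forbidden on each edge. The standard instance has values in the circle $\TT=\R/\Z$. A \emph{circular $r$-colouring} places adjacent vertices at distance at least $1/r$ in $\TT$, and the least possible $r$ is the circular chromatic number $\chi_c$ of Vince~\cite{vince}. Its ceiling is the chromatic number, and $\chi_c\le 2+1/k$ holds precisely for the graphs with a homomorphism to the odd cycle $C_{2k+1}$. Circular colourings are also the setting for the duality between colourings and local flows on surfaces established by DeVos, Goddyn, Mohar, Vertigan and Zhu~\cite{DGMVZ}.

The list version of $\chi_c$ is the \emph{circular choosability} $\cch$, introduced by Mohar~\cite{mohar} and Zhu~\cite{zhu}. Mohar asked for its supremum over planar graphs, the analogue of the number five for ordinary list colouring. Havet, Kang, M\"uller and Sereni~\cite{HKMS} showed that the answer lies between $6$ and $8$, and gave upper and lower bounds for each girth. Zhu~\cite{zhu} bounded $\cch$ by twice the degeneracy. Norine, Wong and Zhu~\cite{NWZ} used the Combinatorial Nullstellensatz to bound it by the maximum average degree when the graph is bipartite. Without lists, density conditions have been obtained by discharging for particular targets, such as $C_5$ by Dvo\v r\'ak and Postle~\cite{DP} and $C_7$ by Postle and Smith-Roberge~\cite{PS}.

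Here we prove one bound for all graphs and all values of $r$. For a loopless graph $\Gamma$ with at least one edge,
\begin{equation}\label{eq:main}
\chi_c(\Gamma)\ \le\ \cch(\Gamma)\ \le\ 2\max_{H}\frac{e(H)}{v(H)-1},
\end{equation}
where $H$ ranges over the connected subgraphs with at least two vertices. Equality holds throughout for complete graphs and odd cycles. The bound is also sharp for planar graphs of every girth: the supremum of $\cch$ over planar graphs of girth at least $k$ is $2k/(k-2)$. In particular the answer to Mohar's question is $6$.

Inequality~\eqref{eq:main} is a case of Theorem~\ref{thm:main}, in which the graph may be signed and the permitted differences may form any closed sets. Only the measures of these sets matter.

The proof discretizes $\TT$ to the field $\F_p$ and applies the Combinatorial Nullstellensatz. As in the work of Alon and Tarsi~\cite{AT} and of Alon, Linial and Meshulam~\cite{ALM}, one must then show that a product of linear forms does not vanish modulo the $p$-th powers of the variables. Related results on hyperplane covers~\cite{NPT}, and the recent proof of the additive basis conjecture~\cite{ABC}, hold for a fixed prime in all dimensions, but do not give the constant required for~\eqref{eq:main}. For a problem on the circle we may instead fix the graph and let $p$ tend to infinity. In this limit a theorem of Hara and Yoshida~\cite{HY} reduces the non-vanishing to the convergence of an integral over $\C^n$, and the convergence follows from Edmonds' description of the matroid polytope.

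\subsubsection*{Organization}

Section~\ref{sec:prelim} contains definitions and the three published results on which the main proof rests. Theorem~\ref{thm:main} is stated in Section~\ref{sec:main}. Its consequences for circular choosability are drawn in Section~\ref{sec:cor}, and it is proved in Section~\ref{sec:proof}. Section~\ref{sec:other} applies the same method to critical graphs, homomorphisms to odd cycles, and local flows. The examples showing that the planar bounds are sharp are in Appendix~\ref{app:lower}.

\section{Graphs, maps and circular colourings}\label{sec:prelim}

Graphs are finite and may have multiple edges. They have no loops, except in Section~\ref{sec:flows}. We write $v(\Gamma)$ and $e(\Gamma)$ for the numbers of vertices and edges of $\Gamma=(V,E)$. If $E\neq\emptyset$, the \emph{fractional arboricity} of $\Gamma$ is
\[
\gamma(\Gamma):=\max_H \frac{e(H)}{v(H)-1},
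\]
the maximum being over connected subgraphs with at least two vertices. Thus $\gamma(\Gamma)\ge1$.

\subsection{Maps and signed graphs}

Surfaces are compact, connected and without boundary. The \emph{Euler genus} $s$ is $2g$ for the sphere with $g$ handles and $g$ for the sphere with $g$ cross-caps. A \emph{map} is a graph embedded in a surface so that every face is a disc, although our colouring results do not need this condition on the faces. If a connected graph $H$ has a cycle, has girth at least $k\ge3$, and embeds in a surface of Euler genus $s$, then Euler's formula gives
\begin{equation}\label{eq:euler}
e(H)\le \frac{k}{k-2}\,\bigl(v(H)-2+s\bigr).
\end{equation}
The \emph{edge-width} of an embedded graph is the least length of a non-contractible cycle. An embedded graph with no such cycle is planar. For these facts see~\cite{MT}.

A \emph{signed graph} is a graph with a function $\sigma:E\to\{1,-1\}$. A subgraph is \emph{balanced} if each of its cycles has an even number of negative edges. We fix a direction for every edge, and associate with an edge $e$ from $u$ to $v$ the linear form
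\[
\ell_e(x):=x_v-\sigma(e)x_u .
\]
An ordinary graph is regarded as having all signs positive, and then $(\ell_e(x))_{e\in E}$ is the tension of the colouring $x$.

For a connected subgraph $H$, the solutions in $\Q^{V(H)}$ of the equations $\ell_e=0$, $e\in E(H)$, are the multiples of a vector with entries $\pm1$ if $H$ is balanced. Otherwise the only solution is zero. So these forms have rank $v(H)-1$ if $H$ is balanced and rank $v(H)$ if it is not. Together with any coordinate form $x_v$, $v\in V(H)$, they have rank $v(H)$ in both cases.

\subsection{Circular colourings and lists}

Let $\mu$ be Lebesgue measure on $\TT=\R/\Z$, and let $\|z\|$ be the distance from $z\in\TT$ to $0$.

\begin{definition}
For real $r\ge2$, a \emph{circular $r$-colouring} of $\Gamma$ is a function $x:V\to\TT$ with $\|x_u-x_v\|\ge 1/r$ for every edge $uv$.

For $t\ge2$, the graph $\Gamma$ is \emph{circularly $t$-choosable} if, for every $r\ge t$ and all open sets $L_v\subseteq\TT$ with $\mu(L_v)\ge t/r$, it has a circular $r$-colouring with $x_v\in L_v$ for all $v\in V$. The infimum of such $t$ is $\cch(\Gamma)$.
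\end{definition}

This is the definition of~\cite{zhu}, with the circle scaled to length one. Taking $r=t$ and $L_v=\TT$ shows that $\chi_c\le\cch$.

\begin{remark}
The parameter is often defined by lists of at least $tq$ elements of $\Z_n$, adjacent vertices being required to receive colours at cyclic distance at least $q$. A circularly $t$-choosable graph can be coloured from such lists: take $r=n/q$, replace each colour $j$ by the arc $(j/n,(j+1)/n)$, and round down.
\end{remark}

\subsection{Three results from the literature}

\begin{theorem}[Alon~\cite{alon}]\label{thm:alon}
Let $g\in\F_p[X_1,\dots,X_n]$. If some monomial of degree $\deg g$, with all exponents less than $p$, has non-zero coefficient in $g$, then $g(y)\ne0$ for some $y\in\F_p^n$.
\end{theorem}

\begin{theorem}[Edmonds~\cite{edmonds}]\label{thm:edmonds}
Let $\rk$ be the rank function of a matroid on $I$. If $\lambda\in\R_{\ge0}^I$ satisfies $\sum_{i\in F}\lambda_i\le\rk(F)$ for all $F\subseteq I$, then $\lambda$ is a convex combination of indicator vectors of independent sets.
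\end{theorem}

Let $f\in\Z[X_1,\dots,X_n]$ be non-zero with $f(0)=0$. Its \emph{log canonical threshold} at the origin is
\[
\lct(f):=\sup\{c>0 : |f|^{-2c}\text{ is integrable on a neighbourhood of $0$ in }\C^n\}.
\]
For a prime $p$ and an integer $j\ge1$, let $\nu_f(p^j)$ be the largest $\nu\ge0$ such that the reduction of $f^\nu$ modulo $p$ lies outside the ideal $(X_1^{p^j},\dots,X_n^{p^j})$. The limit
\[
\fpt_p(f):=\lim_{j\to\infty}\frac{\nu_f(p^j)}{p^j}
\]
exists and is called the \emph{$F$-pure threshold}. The following consequence of the work of Hara and Yoshida~\cite{HY} is stated in this form by Musta\c{t}\u{a}, Takagi and Watanabe~\cite[Section~3]{MTW}.

\begin{theorem}[\cite{HY,MTW}]\label{thm:HY}
For every such $f$ we have $\fpt_p(f)\to\lct(f)$ as the prime $p$ tends to infinity.
\end{theorem}

\section{Colourings with prescribed differences}\label{sec:main}

\begin{theorem}\label{thm:main}
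Let $(\Gamma,\sigma)$ be a signed graph. Let $A_e$ for $e\in E$ and $L_v$ for $v\in V$ be non-empty closed subsets of $\TT$. For a subgraph $H$ put
\[
b(H):=\sum_{e\in E(H)}\bigl(1-\mu(A_e)\bigr).
\]
Suppose that
\begin{enumerate}[(i)]
\item $b(H)\le v(H)-1$ for every connected balanced subgraph $H$, and
\item $b(H)\le\sum_{v\in V(H)}\mu(L_v)$ for every connected subgraph $H$.
\end{enumerate}
Then there is $x:V\to\TT$ with $x_v\in L_v$ for all $v\in V$ and $\ell_e(x)\in A_e$ for all $e\in E$.
\end{theorem}

In outline, each vertex and each edge imposes a condition on one linear form. Hypotheses (i) and (ii) say that the total measure forbidden by any family of these conditions is at most the rank of the family. We show that, with a little slack, this rank condition suffices over $\F_p$ for large $p$ (Lemma~\ref{lem:finite}). Compactness then removes the slack on the circle (Proposition~\ref{prop:torus}). The details follow the corollaries.

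\subsection{Corollaries to Theorem~\ref{thm:main}}\label{sec:cor}

\begin{corollary}\label{cor:cch}
Every graph $\Gamma$ with at least one edge is circularly $2\gamma(\Gamma)$-choosable.
\end{corollary}

\begin{proof}
Put $t=2\gamma(\Gamma)$ and $n=v(\Gamma)$. Let $r\ge t$, and let open sets $L_v$ of measure at least $t/r$ be given. Choose closed sets $L'_v\subseteq L_v$ with $\mu(L'_v)\ge(1-1/n)\,t/r$. Let $A_e=\{z:\|z\|\ge1/r\}$, a non-empty closed set of measure $1-2/r$. For every connected subgraph $H$,
\[
b(H)=\frac{2e(H)}{r}\le\frac tr\,\bigl(v(H)-1\bigr).
\]
The right-hand side is at most $v(H)-1$ because $t\le r$. It is at most $\sum_{v\in V(H)}\mu(L'_v)$ because $v(H)\le n$. Theorem~\ref{thm:main}, with all signs positive, gives the colouring.
\end{proof}

For example, a subgraph $H$ of a simple graph of maximum degree $\Delta$ satisfies
\[
\frac{2e(H)}{v(H)-1}\le\min\Bigl\{v(H),\ \frac{\Delta\, v(H)}{v(H)-1}\Bigr\}\le\Delta+1,
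\]
so $\cch\le\Delta+1$. For embedded graphs we obtain the following.

\begin{corollary}\label{cor:maps}
Let $\Gamma$ be a graph of girth at least $k\ge3$ embedded in a surface of Euler genus $s$, orientable or non-orientable.
\begin{enumerate}[(a)]
\item If the surface is the sphere or the projective plane, then
\[
\cch(\Gamma)\le\frac{2k}{k-2}.
\]
For each of these two surfaces and each $k$, this is the exact supremum. In particular the supremum of $\cch$ over all planar graphs is $6$.
\item If $s\ge1$, then
\[
\cch(\Gamma)\le h(s):=\frac{7+\sqrt{1+24s}}{2}.
\]
The bound is attained whenever $h(s)$ is an integer and the surface is not the Klein bottle.
\item If $s\ge1$ and the edge-width is at least $w\ge3$, then
\[
\cch(\Gamma)\le\frac{2k}{k-2}\Bigl(1+\frac{s-1}{w-1}\Bigr).
\]
\end{enumerate}
\end{corollary}

\begin{proof}
By Corollary~\ref{cor:cch} it suffices, for the upper bounds, to bound $2e(H)/(n-1)$ for a connected subgraph $H$ with $n\ge2$ vertices. For a tree this ratio is $2$. Otherwise~\eqref{eq:euler} gives
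\begin{equation}\label{eq:ratio}
\frac{2e(H)}{n-1}\le\frac{2k}{k-2}\Bigl(1+\frac{s-1}{n-1}\Bigr).
\end{equation}
This proves the upper bound in (a). The matching lower bound is Proposition~\ref{prop:lower}.

For (b), note that $h=h(s)$ satisfies $h=6+6(s-1)/(h-1)$. If $n\ge h$, then~\eqref{eq:ratio} with $k=3$ bounds the ratio by $h$. If $n<h$, the ratio is at most $n$ because $H$ is simple. When $h$ is an integer and the surface is not the Klein bottle, the complete graph $K_h$ embeds in it~\cite{ringel}, and $\cch(K_h)\ge\chi_c(K_h)=h$.

For (c), use~\eqref{eq:ratio} if $n\ge w$. If $n<w$, then $H$ has no non-contractible cycle. It is therefore planar, and its ratio is at most $2k/(k-2)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Let $(\ell_i)_{i\in I}$ be a finite family of linear forms in $n$ variables with integer coefficients. They define functions $\F_p^n\to\F_p$ and $\TT^n\to\TT$. For $F\subseteq I$, let $\rk(F)$ be the rank of $(\ell_i)_{i\in F}$ over $\Q$, which is also its rank over $\C$.

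\begin{lemma}\label{lem:finite}
Let $\beta_i\ge0$ be real numbers with $\sum_{i\in F}\beta_i<\rk(F)$ for every non-empty $F\subseteq I$. Then for every sufficiently large prime $p$, and all sets $B_i\subseteq\F_p$ with $|B_i|\le\beta_ip$, there is $y\in\F_p^n$ such that $\ell_i(y)\notin B_i$ for all $i\in I$.
\end{lemma}

\begin{proof}
We may assume $I\ne\emptyset$. The hypothesis implies that no $\ell_i$ is zero. Since it consists of finitely many strict inequalities, there are positive integers $D$ and $a_i$, and real numbers $0<\theta<1<c$, such that
\[
\beta_i\le\frac{a_i}{D}\quad(i\in I),
\qquad
\sum_{i\in F}\frac{c\,a_i}{\theta D}\le\rk(F)\quad(F\subseteq I).
\]
Put $f=\prod_{i\in I}\ell_i^{a_i}$. This polynomial does not depend on $p$.

We first bound $\lct(f)$. By Theorem~\ref{thm:edmonds} there are weights $\pi_J\ge0$ with sum $1$, indexed by the sets $J\subseteq I$ of linearly independent forms, such that $ca_i/D=\theta\sum_{J\ni i}\pi_J$ for every $i$. Away from the zeros of $f$, the weighted inequality of arithmetic and geometric means gives
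\[
|f|^{-2c/D}=\prod_J\Bigl(\prod_{i\in J}|\ell_i|^{-2\theta}\Bigr)^{\pi_J}
\le\sum_J\pi_J\prod_{i\in J}|\ell_i|^{-2\theta}.
\]
For each $J$, the forms $\ell_i$ with $i\in J$ are part of a system of linear coordinates on $\C^n$. As $\theta<1$, the function $|z|^{-2\theta}$ is locally integrable on $\C$. Every term on the right is therefore locally integrable, and $\lct(f)\ge c/D$.

Fix $c'$ with $1<c'<c$. By Theorem~\ref{thm:HY}, every sufficiently large prime satisfies
\[
\fpt_p(f)\ge \frac{c'}{D}\qquad\text{and}\qquad \frac{(c'-1)p}{D}\ge1 .
\]
Take such a prime, work in $\F_p[X_1,\dots,X_n]$, and write $\nu=\nu_f(p)$. By definition $f^{\nu+1}\in(X_1^p,\dots,X_n^p)$. Raising to the power $p^{j-1}$ shows that $f^{(\nu+1)p^{j-1}}\in(X_1^{p^j},\dots,X_n^{p^j})$, so $\nu_f(p^j)<(\nu+1)p^{j-1}$ for all $j$. Hence $\fpt_p(f)\le(\nu+1)/p$, and
\[
\nu\ge\frac{c'p}{D}-1\ge\frac pD .
\]

Now let the sets $B_i$ be given, and put
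\[
g=\prod_{i\in I}\prod_{z\in B_i}(\ell_i-z),
\qquad
g_0=\prod_{i\in I}\ell_i^{|B_i|}.
\]
Since $|B_i|\le a_ip/D\le a_i\nu$, the polynomial $g_0$ divides $f^\nu$. As $f^\nu$ lies outside $(X_1^p,\dots,X_n^p)$, so does $g_0$. Thus $g_0$ contains a monomial with all exponents less than $p$. In particular $g_0\neq0$, and it is the homogeneous part of $g$ of highest degree. Theorem~\ref{thm:alon} gives $y\in\F_p^n$ with $g(y)\ne0$, as required.
\end{proof}

\begin{proposition}\label{prop:torus}
Let $A_i\subseteq\TT$, $i\in I$, be non-empty closed sets such that
\begin{equation}\label{eq:rank}
\sum_{i\in F}\bigl(1-\mu(A_i)\bigr)\le\rk(F)\qquad\text{for all }F\subseteq I .
\end{equation}
Then there is $x\in\TT^n$ with $\ell_i(x)\in A_i$ for all $i\in I$.
\end{proposition}

\begin{proof}
For $\eta>0$ let $A_i^\eta$ be the set of points at distance at most $\eta$ from $A_i$. Fix $\eta$ and let $I'=\{i\in I:A_i^\eta\ne\TT\}$. For $i\in I'$, some component of $\TT\setminus A_i$ is an open arc of length greater than $2\eta$, and $A_i^\eta$ contains a piece of length $\eta$ at each end of it. Therefore
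\[
\beta_i:=1-\mu(A_i^\eta)\le1-\mu(A_i)-2\eta .
\]
By~\eqref{eq:rank}, the numbers $\beta_i$, $i\in I'$, satisfy the hypothesis of Lemma~\ref{lem:finite}. Choose a prime $p>1/\eta$ for which its conclusion holds, and set
\[
B_i=\{j\in\F_p : j/p\notin A_i^{2\eta}\}.
\]
The arcs $[j/p,(j+1)/p)$ with $j\in B_i$ are disjoint from one another and from $A_i^\eta$, so $|B_i|\le\beta_ip$. The lemma gives $y\in\F_p^n$ such that the point $x^\eta=y/p\in\TT^n$ satisfies $\ell_i(x^\eta)\in A_i^{2\eta}$ for all $i\in I'$. The same holds trivially for $i\notin I'$.

By compactness, the points $x^\eta$ converge to some $x\in\TT^n$ along a sequence of values $\eta\to0$. Since each $A_i$ is closed, $\ell_i(x)\in A_i$ for all $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We apply Proposition~\ref{prop:torus} to the forms $\ell_e$ with the sets $A_e$, together with the coordinate forms $x_v$ with the sets $L_v$. A subfamily consists of a set $F$ of edges and a set $W$ of vertices. Both sides of~\eqref{eq:rank} are additive over the components of the graph $(V,F)$, so consider one such component $H$, possibly a single vertex.

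If $H$ is balanced and contains no vertex of $W$, its forms have rank $v(H)-1$, and the required inequality is hypothesis (i). Otherwise they have rank $v(H)$, and hypothesis (ii) gives
\[
b(H)+\sum_{v\in W\cap V(H)}\bigl(1-\mu(L_v)\bigr)
\le\sum_{v\in V(H)}\mu(L_v)+\sum_{v\in V(H)}\bigl(1-\mu(L_v)\bigr)=v(H).\qedhere
\]
\end{proof}

\section{Other consequences}\label{sec:other}

\subsection{Critical graphs and odd cycles}

Theorem~\ref{thm:main} shows that a graph with no admissible colouring has a dense subgraph. A contraction argument, familiar from group connectivity~\cite{JLPT}, shows that a minimal such graph is itself dense.

\begin{theorem}\label{thm:critical}
Let $\Gamma=(V,E)$ be a connected graph with all signs positive, and let $A_e\subseteq\TT$, $e\in E$, be non-empty closed sets. Suppose that the conditions $\ell_e(x)\in A_e$ have no common solution $x\in\TT^V$, while every proper subfamily of them has one. Then
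\[
\sum_{e\in E}\bigl(1-\mu(A_e)\bigr)>v(\Gamma)-1 .
\]
\end{theorem}

\begin{proof}
For $F\subseteq E$ put $b(F)=\sum_{e\in F}(1-\mu(A_e))$. Suppose that $b(E)\le v(\Gamma)-1=\rk(E)$. The function $b-\rk$ is then non-positive at $E$ and zero at $\emptyset$, so it attains its maximum at a proper subset $F$ of $E$. Consequently
\begin{equation}\label{eq:contract}
b(F')\le\rk(F\cup F')-\rk(F)\qquad\text{for all }F'\subseteq E\setminus F .
\end{equation}
Let $x$ satisfy the conditions indexed by $F$. Consider functions $y:V\to\TT$ that are constant on each component of $(V,F)$. The expressions $\ell_e(y)$, $e\in E\setminus F$, are integer linear forms in one variable for each component, and their rank function is the right-hand side of~\eqref{eq:contract}. By Proposition~\ref{prop:torus} we can choose $y$ with $\ell_e(y)\in A_e-\ell_e(x)$ for all $e\in E\setminus F$. Since $\ell_e(y)=0$ for $e\in F$, the colouring $x+y$ satisfies every condition, a contradiction.
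\end{proof}

\begin{corollary}\label{cor:critical}
Let $r\ge2$. If $\Gamma$ has no circular $r$-colouring but all its proper subgraphs have one, then
\[
e(\Gamma)>\frac r2\,\bigl(v(\Gamma)-1\bigr).
\]
In particular, a minimal graph with no homomorphism to $C_{2k+1}$ has more than $(1+\frac1{2k})(v(\Gamma)-1)$ edges.
\end{corollary}

\begin{proof}
Such a graph is connected. Apply Theorem~\ref{thm:critical} with $A_e=\{z:\|z\|\ge1/r\}$, and take $r=2+1/k$ for the last statement.
\end{proof}

For $C_5$ this recovers the coefficient $5/4$ of Dvo\v r\'ak and Postle~\cite{DP}, with a slightly weaker additive term. For $C_7$ it raises the coefficient $17/15$ of Postle and Smith-Roberge~\cite{PS} to $7/6$. Since the sets $A_e$ may be translated independently, the corollary also holds for the circular colourings of signed graphs in~\cite{NWZsigned}, where the arc is turned through half a circle on negative edges.

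The planar case of Jaeger's circular flow conjecture~\cite{jaeger}, in its odd-girth form, asserts that planar graphs with no odd cycle shorter than $4k+1$ map to $C_{2k+1}$. Lov\'asz, Thomassen, Wu and Zhang~\cite{LTWZ} proved this with $6k+1$ in place of $4k+1$. Corollary~\ref{cor:critical} leaves only the case of odd-girth exactly $4k+1$.

\begin{corollary}\label{cor:odd}
Every planar graph with no odd cycle shorter than $4k+3$ has a homomorphism to $C_{2k+1}$.
\end{corollary}

\begin{proof}
Take a counterexample $\Gamma$ with $v(\Gamma)+e(\Gamma)$ least, embedded in the plane. All its proper subgraphs map to $C_{2k+1}$. It is not bipartite, so it has finite odd-girth $g\ge4k+3$. It is $2$-connected, because $C_{2k+1}$ is vertex-transitive.

The Folding Lemma of Klostermeyer and Zhang~\cite{KZ} says that if a facial cycle of a plane graph of odd-girth $g$ has length other than $g$, then the two neighbours on that cycle of one of its vertices can be identified without changing the odd-girth. The resulting planar graph would be a smaller counterexample. So every face has length $g$, and Euler's formula gives
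\[
e(\Gamma)=\frac{g}{g-2}\bigl(v(\Gamma)-2\bigr)\le\frac{4k+3}{4k+1}\bigl(v(\Gamma)-2\bigr)<\frac{2k+1}{2k}\bigl(v(\Gamma)-1\bigr).
\]
This contradicts Corollary~\ref{cor:critical}.
\end{proof}

\subsection{Local flows}\label{sec:flows}

In this subsection loops are allowed. A map $M$ has an underlying signed graph, in which the twisted edges are negative. The orientable components of a submap are the balanced components of the corresponding signed subgraph, and we write $k_{\mathrm o}$ for their number. The local $\TT$-flows of $M$ are the flows of this signed graph; see~\cite[Section~4]{GLRV}. In our notation they are the functions $\varphi:E\to\TT$ for which the coefficient of every $x_v$ in the formal sum $\sum_e\varphi(e)\ell_e$ is zero. When $M$ is orientable, they correspond to the ordinary flows of the underlying graph.

\begin{proposition}\label{prop:flows}
Let $M$ be a map with $m\ge2$ edges whose underlying graph is $3$-edge-connected, and let $A_e\subseteq\TT$ be closed sets. Suppose that either
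\begin{enumerate}[(a)]
\item $M$ is orientable and $\mu(A_e)\ge\frac23-\frac1m$ for every edge $e$, or
\item $M\backslash e$ is non-orientable and $\mu(A_e)\ge\frac23$ for every edge $e$.
\end{enumerate}
Then $M$ has a local $\TT$-flow $\varphi$ with $\varphi(e)\in A_e$ for every edge $e$.
\end{proposition}

\begin{proof}
Let $\varphi_1,\dots,\varphi_n$ be a basis of the lattice of integer local flows. For $x\in\TT^n$ the function $\sum_jx_j\varphi_j$ is a local $\TT$-flow, and its value on an edge is an integer linear form in $x$. These forms represent the dual of the matroid of the forms $\ell_e$. Their rank function is therefore
\[
\rk^*(F)=|F|+\rk(E\setminus F)-\rk(E)=|F|+k_{\mathrm o}(M)-k_{\mathrm o}(M\backslash F).
\]
We verify~\eqref{eq:rank} for a non-empty set $F$. Let $c$ be the number of components of $M\backslash F$. If $c\ge2$, then at least three edges of $F$ leave each component, so $c\le 2|F|/3$.

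In case (a) we have $\rk^*(F)=|F|+1-c$. This equals $|F|$ if $c=1$, and is at least $|F|/3+1$ if $c\ge2$. Either way it is at least $(\frac13+\frac1m)|F|$.

In case (b) we have $k_{\mathrm o}(M)=0$. If $c\ge2$, then $\rk^*(F)\ge|F|-c\ge|F|/3$. If $c=1$, then $k_{\mathrm o}(M\backslash F)$ is at most $1$, and is $0$ when $|F|=1$, so $\rk^*(F)\ge|F|/2$. Proposition~\ref{prop:torus} now applies in both cases.
\end{proof}

The circular flow number $\Phi_c(\Gamma)$ is the least $r$ for which $\Gamma$ has a $\TT$-flow with $\|\varphi(e)\|\ge1/r$ on every edge~\cite{GTZ}. Seymour's theorem~\cite{seymour} says that $\Phi_c\le6$ for bridgeless graphs. The inequality is always strict.

\begin{corollary}\label{cor:six}
Every bridgeless graph $\Gamma$ with $m\ge2$ edges satisfies $\Phi_c(\Gamma)\le 6m/(m+3)$.
\end{corollary}

\begin{proof}
The bound increases with $m$ and exceeds $2$, and a single loop has $\Phi_c=2$. So we may treat the components separately and use induction on $m$. If $\{e,e'\}$ is an edge cut, then $\Gamma/e$ is bridgeless, and each flow of $\Gamma/e$ extends to a flow of $\Gamma$ with $\varphi(e)=\pm\varphi(e')$. We may therefore assume that $\Gamma$ is $3$-edge-connected. Apply Proposition~\ref{prop:flows}(a) to an orientable map with underlying graph $\Gamma$, taking $A_e=\{z:\|z\|\ge(m+3)/(6m)\}$.
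\end{proof}

Equality holds for three parallel edges, for $K_4$ and for the Petersen graph, whose circular flow numbers are $3$, $4$ and $5$.

\section{Concluding remarks}

The rank condition~\eqref{eq:rank} determines the supremum of circular choosability for planar and projective-planar graphs of every girth. Three questions remain beyond the argument given here.

\paragraph{Going below the rank condition}
Proposition~\ref{prop:torus} uses nothing about the permitted sets except their measures. For ordinary circular colourings and flows they are all the same symmetric arc, and one expects to do better. We do not settle the case of odd-girth $4k+1$ in Corollary~\ref{cor:odd}. Nor do we prove Tutte's $5$-flow conjecture, since the bound in Corollary~\ref{cor:six} tends to $6$. Is there an $\varepsilon>0$ with $\Phi_c\le6-\varepsilon$ for all bridgeless graphs?

\paragraph{Finding the colouring}
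Our proof gives no efficient way of constructing the colouring. Can the colouring in Corollary~\ref{cor:cch} be found in polynomial time when the lists are finite unions of arcs with rational endpoints? A combinatorial proof of the planar bound $6$ would already be of interest.

\paragraph{Nonabelian groups}
Local flows and local tensions are defined in~\cite{GLRV} for nonabelian groups as well. Does Proposition~\ref{prop:flows} have an analogue for compact connected Lie groups, with $\mu$ the Haar measure? The flow equations then depend on the cyclic order of the edges at each vertex, and their solutions are no longer parametrized by linear forms.

\appendix

\section{Sharpness for planar graphs}\label{app:lower}

The following lower bound is due to Havet, Kang, M\"uller and Sereni~\cite{HKMS}. We include a proof so that Corollary~\ref{cor:maps}(a) can be checked in full.

\begin{proposition}\label{prop:lower}
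Let $k\ge3$ and $2<t<2k/(k-2)$. There is a planar graph of girth at least $k$ that is not circularly $t$-choosable.
\end{proposition}

\begin{proof}
Scale the circle to a large circumference $r$, so that adjacent vertices must be at distance at least $1$ and lists must have length at least $t$. We use the following observation repeatedly.
\begin{quote}
Suppose that the colour of a vertex lies in $(\alpha,\beta)$, where $\beta-\alpha<2$. Then its neighbours cannot use the interval $[\beta-1,\alpha+1]$, of length $2-(\beta-\alpha)$. So a neighbour whose colour lies in $(\beta-1,\beta-1+d)$ is confined to an open interval of length $\beta-\alpha+d-2$, and cannot be coloured if this number is not positive.
\end{quote}

Put $\tau=t-2$, so that $(k-2)\tau<4$. Choose $\eta>0$ with $(k-2)\tau+2\eta<4$, and then $d\in(0,2)$ with $d\ge(k-2)\tau+2\eta-2$. Let $m$ be the least positive integer with $d-(m-1)(2-d)\le0$. Put $a=\lceil(k-1)/2\rceil$ and $b=\lfloor(k-1)/2\rfloor$.

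Take two vertices $u$ and $v$. A \emph{gadget} is a path $w_1\cdots w_m$ together with internally disjoint paths, called spokes, from each $w_i$ to $u$ and to $v$. These have lengths $a$ and $b$ respectively when $i$ is odd, and $b$ and $a$ when $i$ is even. A union of gadgets sharing only $u$ and $v$ is planar. A cycle through exactly one of $u,v$ has length at least $\min\{a+b+1,\,2b+2\}\ge k$. A cycle through both has length at least $2\min\{a+b,\,2b+1\}\ge k$. So the girth is at least $k$.

Fix three equally spaced points on the circle. Give $u$ and $v$ open intervals of length $t$ around the first and second of them as lists. Cover each of these lists by finitely many open intervals of length $\eta$. For each pair $(U,U')$ of covering intervals, one for $u$ and one for $v$, attach one gadget. We choose its lists so that it cannot be coloured when $x_u\in U$ and $x_v\in U'$.

Along each spoke, starting from $u$ or $v$, choose intervals of length $t$ as in the observation. The $j$-th internal vertex is then confined to an interval of length $\eta+j\tau$, which is less than $2$ because $j\le a-1\le(k-2)/2$. A spoke of length $j$ thus excludes from $w_i$ an interval of length $2-\eta-(j-1)\tau$. Let the list of $w_i$ consist of the interiors of its two excluded intervals and an open interval $J_i$ of length $d$ near the third point. All the intervals used lie within a distance of their respective points that does not depend on $r$. For large $r$ the three parts of the list are therefore disjoint, and their total length is
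\[
4-2\eta-(k-3)\tau+d\ge t .
\]

The vertex $w_i$ must take its colour in $J_i$. Centre $J_1$ at the third point, and choose $J_2,\dots,J_m$ successively as in the observation. Then $w_i$ is confined to an open interval of length $d-(i-1)(2-d)$, and $w_m$ cannot be coloured.

Every choice of colours for $u$ and $v$ is ruled out by one of the gadgets, so the graph has no colouring from these lists.
\end{proof}

\end{document}
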